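\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\via}{via}
\DeclareMathOperator{\hub}{hub}
\DeclareMathOperator{\own}{own}
\DeclareMathOperator{\Reach}{Reach}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\R}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\title{Sublinear Worst-Case Shortest Paths\\in Weighted Unit-Disk Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact distance oracles for weighted unit-disk graphs in constant dimension. Karczmarz, Pawlewicz and Sankowski [SoCG '21] achieved sublinear query time for uniformly random points. For arbitrary points, no exact oracle with truly subquadratic space and truly sublinear query time has been known, even in the plane.

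In this paper we construct one. For every $\delta>0$, every weighted unit-disk graph on $n$ points in the plane has an exact oracle with $n^{2-\Omega(\delta^2)}$ space and $O(n^\delta)$ worst-case query time. In any constant dimension we obtain $O(n^{2-\eps})$ space and $O(n^{1-\eps})$ query time for some $\eps>0$. The latter bound holds for all directed graphs whose edges and weights are given by a semialgebraic formula of constant complexity, including ball graphs, transmission graphs and segment intersection graphs.

We also show that weighted unit-disk graphs in the plane simulate reachability in arbitrary layered graphs with logarithmic overhead. Under conjectures from fine-grained complexity, it follows that polylogarithmic query time requires almost quadratic space, that truly sublinear query time requires almost quadratic preprocessing time, and that computing the diameter requires almost quadratic time. All three statements are known to be false for unweighted unit-disk graphs.
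\end{abstract}

\section{Introduction}

An \emph{exact distance oracle} for a graph $G$ is a data structure that returns the length of a shortest path between two query vertices. One can always tabulate all $n^2$ answers, or store only the graph and run a single-source shortest paths (SSSP) algorithm for each query. The first question to ask about a graph class is whether both solutions can be beaten at once, that is, whether $O(n^{2-\eps})$ space and $O(n^{1-\eps})$ query time are possible for some $\eps>0$. We call such an oracle \emph{non-trivial}.

For planar graphs, even almost linear space and polylogarithmic query time are possible~\cite{CGMW19}. The known constructions for other classes rely mostly on small separators or, for unweighted graphs, on bounded VC-dimension~\cite{CCGKLZ25}. Dense geometric graphs with real weights are out of reach of both tools, although they are described by only $O(n)$ numbers.

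\subsection{Shortest paths in weighted unit-disk graphs}

The vertices of a \emph{weighted unit-disk graph} are points of $\R^d$. Two points at Euclidean distance at most $r$ are joined by an edge whose weight is that distance. In the plane, SSSP can be solved in $O(n\log^2 n)$ time, as shown by Wang and Xue~\cite{WX20} following Cabello and Jej\v{c}i\v{c}~\cite{CJ15}. Approximate queries in the plane are also well understood. After the work of Gao and Zhang~\cite{GZ05} and of Chan and Skrepetos~\cite{CS19}, a $(1+\eps)$-approximate oracle with linear space and constant query time was recently given by de Berg, Gudmundsson and Wong~\cite{BGW26}.

Exact queries have been studied on random inputs. Sedgewick and Vitter~\cite{SV86} analyzed the $A^*$ search for uniformly random points. Karczmarz, Pawlewicz and Sankowski~\cite{KPS21} obtained sublinear expected query time in that model after near-linear preprocessing, by confining the search to a thin region around the query segment. They pointed out that no non-trivial oracle is known in the worst case, even for $d=2$. They also suggested that near-linear space and sublinear query time might be attainable there.

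Subsequent progress concerns hop distances or approximation. Chan, Chang, Gao, Kisfaludi-Bak, Le and Zheng~\cite{CCGKLZ25} gave an exact oracle for \emph{unweighted} unit-disk graphs in the plane with $n^{2-1/20+o(1)}$ space and preprocessing time and polylogarithmic query time. They also computed the diameter of such graphs in truly subquadratic time. Non-trivial oracles with additive error $2$ exist for unweighted string graphs (see~\cite{FKLL26}), and with stretch $1+\eps$ for weighted transmission graphs~\cite{AKMR26}. As far as we know, the worst-case problem of~\cite{KPS21} has remained open in every dimension $d\geq 2$.

\subsection{Our results}

We show that non-trivial oracles exist for all point sets. In the plane, the exponent of the query time can be made arbitrarily small.

\begin{theorem}\label{t:plane}
For every fixed $\delta\in(0,1)$ there is $\eps=\Omega(\delta^2)$ such that every weighted unit-disk graph on $n$ points in the plane has an exact distance oracle with $O(n^{2-\eps})$ space and $O(n^{\delta})$ worst-case query time.
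\end{theorem}

In higher dimensions we use very little about balls. Call a weighted directed graph on points of $\R^d$ \emph{semialgebraic} if its weights are positive and the statement ``$uv$ is an edge of weight at most $\lambda$'' is a Boolean combination of $O(1)$ polynomial inequalities of degree $O(1)$ in $u,v,\lambda$.

\begin{theorem}\label{t:general}
Every semialgebraic graph on $n$ vertices has an exact distance oracle with $O(n^{2-\eps})$ space and $O(n^{1-\eps})$ worst-case query time. Here $\eps>0$ depends only on $d$ and on the number and degree of the polynomials. In particular, this holds for weighted unit-disk graphs in every constant dimension.
\end{theorem}

Theorem~\ref{t:general} covers ball graphs and transmission graphs with arbitrary radii and with Euclidean, squared Euclidean or unit weights. It also covers hop distances in intersection graphs of segments, triangles or boxes. Both oracles are built in expected polynomial time, and their queries are deterministic and always correct. The constants $\eps$ are very small and we do not optimize them.

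These bounds are much weaker than those for planar graphs. Our last theorem gives a reason. A \emph{layered graph} is a digraph with vertex classes $V_0,\ldots,V_h$ in which each arc leads from some $V_i$ to $V_{i+1}$ and each vertex lies on a path from $V_0$ to $V_h$.

\begin{theorem}\label{t:embed}
Given a layered graph with $m\geq2$ arcs, one can construct in $m\log^{O(1)}m$ time a weighted unit-disk graph $G$ on $O(m\log m)$ points in the plane, a number $\Lambda$, and a vertex $\hat v$ of $G$ for each $v\in V_0\cup V_h$, such that:
\begin{enumerate}[(a)]
\item $s\in V_0$ reaches $t\in V_h$ if and only if $\dist_G(\hat s,\hat t)\leq\Lambda$;
\item every $s\in V_0$ reaches every $t\in V_h$ if and only if the diameter of $G$ is at most $\Lambda$.
\end{enumerate}
The coordinates, the radius and $\Lambda$ are $O(\log m)$-bit integers.
\end{theorem}

\begin{corollary}\label{c:hard}
Let $\eps\in(0,1)$. The following hold for weighted unit-disk graphs in the plane.
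\begin{enumerate}[(a)]
\item An exact oracle with $O(n^{2-\eps})$ space and polylogarithmic query time gives a data structure of size $\Ot(N^{2-\eps})$ that, for a family of sets of total size $N$, tests two given members for disjointness in polylogarithmic time.
\item An exact oracle with $O(n^{2-\eps})$ preprocessing time and $O(n^{1-\eps})$ query time gives, for every fixed $k$, a randomized $\Ot(m^{2-\eps})$-time algorithm detecting a $k$-cycle in an $m$-arc digraph.
\item An $O(n^{2-\eps})$-time diameter algorithm solves Orthogonal Vectors for $N$ vectors of dimension $D$ in $\Ot((ND)^{2-\eps})$ time.
\end{enumerate}
\end{corollary}

The three conclusions contradict, respectively, the conjectured hardness of set disjointness with polylogarithmic query time~\cite{GKLP17}, the $k$-Cycle Hypothesis~\cite{AHRVW19}, and the Orthogonal Vectors Conjecture~\cite{Wil05}.\footnote{The reductions are unconditional, and each produces an algorithm in the model of computation of the assumed one. Several other fine-grained hypotheses have recently been refuted or announced to be false. To our knowledge these three remain open; for Orthogonal Vectors see~\cite{Chu26}. The set intersection structure of~\cite{AV26} saves a polynomial factor in space only with polynomial query time.} Under the first, $\eps$ must tend to zero with $\delta$ in Theorem~\ref{t:plane} at least in the sense that the query time cannot be made polylogarithmic. Under the second, the near-linear preprocessing and truly sublinear query time of~\cite{KPS21} cannot be had together in the worst case. Item (c), together with~\cite{CCGKLZ25}, conditionally answers the question of Bringmann et al.~\cite{BKKNP22} whether Euclidean weights affect the complexity of the diameter; their own lower bound for balls needs three dimensions. We do not settle whether near-linear \emph{space} allows truly sublinear queries when the preprocessing time is unrestricted.

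\paragraph{The idea of the oracle.}
As in~\cite{KPS21}, we search inside ellipses, but ours are taken in the graph metric. We store all distances to and from $n/K$ random \emph{hubs}. Let $U(s,z)$ be the length of the best $s\to z$ route through a hub. The \emph{ellipse} of $(s,z)$ consists of the vertices $v$ with $\dist(s,v)+\dist(v,z)<U(s,z)$. It has only about $K$ vertices, whatever the graph. We also store all distances to $n/k$ random \emph{landmarks}, where $k$ is much smaller than $K$.

Fix $s$ and consider a vertex $v$. If $v$ lies in the ellipse of $(s,z)$ for more than about $k$ targets $z$, then one of these targets is a landmark. An $A^*$ search from $s$ towards that landmark finds $\dist(s,v)$ after about $K$ steps. Otherwise, a search that starts at $v$ and is pruned by $U(s,\cdot)$ dies out after about $k$ steps. In this way every distance from $s$ is produced by one of few short searches, and \emph{function inversion} finds the right search for a given target. Only $\poly(k)$ values of $U$ are needed per query. Since $k\ll K$, we can afford to compute them recursively from a sparser set of hubs.

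The remaining obstacle is that the graph is dense, so a single step of a search may have $n$ continuations. We show that $\Ot(n/k)$ words per source suffice to list $\poly(k)$ candidates for the children of a vertex in the shortest path tree. In the plane we do this by splitting the tree, which may cross itself heavily, into non-crossing families of segments.

Several ingredients are borrowed. Function inversion is due to Hellman~\cite{Hel80} and to Fiat and Naor~\cite{FN99}. It was applied to data structures in~\cite{GGHPV20,KP19}, and to geometric ones in, e.g.,~\cite{ACDI23}. Landmarks for $A^*$ come from Goldberg and Harrelson~\cite{GH05}. The nested samples, and the bound on the size of an ellipse, follow the analysis of bunches by Thorup and Zwick~\cite{TZ05}.

\section{Preliminaries}\label{s:prelim}

Let $G$ be a directed graph with $n$ vertices. We write $w(u,v)>0$ for the weight of the edge $uv$, and put $w(u,v)=\infty$ for non-edges and $w(v,v)=0$. We assume that $w(u,v)$ can be computed in constant time. The vertices are numbered, so that $V=[n]=\{1,\ldots,n\}$. Graph distances are denoted by $\dist$ and Euclidean distances by $\|u-v\|$. The notation $\Ot$ hides polylogarithmic factors.

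We may assume that all distances are finite. The components of a unit-disk graph can be treated separately. In a semialgebraic graph we give all non-edges a common weight exceeding $n$ times the largest edge weight, which keeps the graph semialgebraic.

We use the real RAM with square roots and $O(\log n)$-bit integers. Reals are never used to pack discrete data. Every stored real is a coordinate, a distance in $G$, a simple expression in $O(1)$ such numbers, or part of a standard geometric data structure built on them.

\paragraph{Sampling.}
Below, $c$ is a sufficiently large constant.

\begin{fact}\label{f:sample}
Let $\mathcal F$ be a family of $\poly(n)$ subsets of $R\subseteq V$, and let $\rho\geq1$. The following hold with high probability.
\begin{enumerate}[(a)]
\item A random subset of $R$ of size $\lceil |R|/\rho\rceil$ meets every member of $\mathcal F$ of size at least $c\rho\log n$. In particular, in each of $\poly(n)$ given linear orders on $R$, only $O(\rho\log n)$ elements precede the first sampled one.
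\item Take $O(\rho\log n)$ independent sets $Q_j\subseteq R$, each containing every element independently with probability $1/\rho$. For every $E\in\mathcal F$ with $|E|\leq\rho$ and every $x\in E$, some $j$ has $Q_j\cap E=\{x\}$.
\end{enumerate}
\end{fact}

Indeed, in (a) a set of size $a$ is missed with probability at most $e^{-a/\rho}$, and in (b) one set $Q_j$ succeeds with probability at least $1/(e\rho)$. Every property that we require of a random choice can be checked in polynomial time. We repeat each choice until it succeeds and regard it as fixed afterwards.

\paragraph{Function inversion.}
We need a version of~\cite{Hel80,FN99} that lists all preimages. Such versions are known (see~\cite{BBM26,DGYZ26}). For our range of parameters the proof is short, so we include it.

\begin{lemma}\label{l:invert}
Let $f:[N]\to[N]\cup\{\bot\}$ be computable in time $T$, and let $\Delta\leq N^{1/4}/2$ be a positive integer. Call $y\in[N]$ \emph{heavy} if $|f^{-1}(y)|>\Delta$. With $\Ot(N/\Delta)$ additional space one can, given $y\in[N]$, either list $f^{-1}(y)$ or report that $y$ is heavy, in $\Ot(\Delta^5T)$ time.
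\end{lemma}

\begin{proof}
Store the at most $N/\Delta$ heavy values and change $f$ to $\bot$ on their preimages. By padding, assume that $N$ is prime. The \emph{key} of $i\in[N]$ is $(0,f(i))$ if $f(i)\neq\bot$, and $(1,i)$ otherwise. At most $\Delta$ indices share a key.

A \emph{table} consists of a $2\Delta$-wise independent function $h$ from keys to $[N]$, given by two random polynomials over $\mathbb F_N$, and of $m=\lfloor N/(8\Delta^3)\rfloor$ \emph{chains}. A chain $i_0,\ldots,i_\Delta$ has an independent uniformly random start $i_0$, and $i_{p+1}$ is the value of $h$ on the key of $i_p$. For each index that is the end of a chain, we store the start of one chain ending there. Given $y$, we follow the same rule for $\Delta$ steps starting from $h(0,y)$. Whenever we meet a stored end, we recompute its chain and report the preimages of $y$ on it. This takes $\Ot(\Delta^3T)$ time.

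Fix $i\in f^{-1}(y)$. For $j\leq m$ and $0\leq p<\Delta$, let $\mathcal E_{j,p}$ be the event that chain $j$ has $i_p=i$, that its keys are distinct, and that no other chain contains any of these keys. These events are disjoint. If one of them occurs, then chain $j$ is stored and $i$ is reported.

Each sequence with distinct keys is equal to chain $j$ with probability $N^{-\Delta-1}$. So the first two conditions hold with probability at least $\frac1N(1-\Delta^2/N)^\Delta\geq\frac1N(1-\Delta^3/N)$. Condition on such a sequence and follow another chain. Until it meets a key of chain $j$, each of its elements is either uniformly random or a repetition of an earlier one. Hence it meets such a key with probability at most $(\Delta+1)^2\Delta/N\leq4\Delta^3/N$. This argument evaluates $h$ at most $2\Delta$ times. A union bound over the other chains gives
\[
\Pr[\mathcal E_{j,p}]\geq\frac1N\Bigl(1-\frac{4m\Delta^3}{N}\Bigr)\geq\frac1{2N}.
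\]
One table therefore reports $i$ with probability at least $m\Delta/(2N)\geq1/(32\Delta^2)$. With high probability, $O(\Delta^2\log N)$ independent tables report every $i$. They take $\Ot(\Delta^2(m+\Delta))=\Ot(N/\Delta)$ space.
\end{proof}

We apply the lemma only with $N\geq n$ and with $\Delta$ bounded by a small power of $n$, so the condition on $\Delta$ always holds.

A \emph{generator} of size $N$ is a deterministic procedure that maps each $i\in[N]$ to $\bot$ or to a triple $(v,\lambda,x)$. We call $v\in V$ the \emph{vertex} and $\lambda$ the \emph{value} of the triple.

\begin{corollary}\label{c:gen}
Consider a generator of size at most $an$, where $a\geq1$, with running time $T$. With $\Ot(n/k)$ additional space one can, given $v$, find a generated triple with vertex $v$ and minimum value, or decide that none exists, in $\Ot(\poly(ak)\cdot T)$ time.
\end{corollary}

\begin{proof}
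Apply Lemma~\ref{l:invert} with $\Delta=\lceil ak\rceil$ to the function mapping an index to the vertex of its triple. For the $O(n/k)$ heavy vertices, store the answer.
\end{proof}

\section{The distance oracle}\label{s:oracle}

We first isolate what the oracle needs from geometry. For $\varphi:V\to\R$, the \emph{parent} $p_\varphi(v)$ of a vertex $v$ is the vertex $u$ that lexicographically minimizes
\begin{equation}\label{eq:parent}
\bigl(\varphi(u)+w(u,v),\ \varphi(u),\ u\bigr).
\end{equation}
Since the weights are positive, the parents of the vertices $v\neq x$ for $\varphi=\dist(x,\cdot)$ form a shortest path tree rooted at $x$. We denote it by $T_x$. The analogous tree in the reverse graph is $T_x^{\mathrm{rev}}$.

\begin{definition}\label{d:search}
A graph is \emph{$\tau$-searchable} if, given a shared structure of size $\Ot(n)$, both the graph and its reverse admit the following data structures, constructible in expected polynomial time.
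\begin{enumerate}[(A)]
\item \emph{Nearest sites.} For any nonempty $X\subseteq V$ and $a:X\to\R$, a structure of size $\Ot(|X|)$ that, given $v\in V$, finds $u\in X$ minimizing $a(u)+w(u,v)$ in $\Ot(\tau)$ time.
\item \emph{Candidate children.} For any $\varphi:V\to\R$ and any positive integer $k\leq n^{1/20}$, a set $X_\varphi\subseteq V$ and a structure, both of size $\Ot(n/k)$. Given $u\in V$ and $\lambda\in\R$, the structure returns a list $L_\varphi(u,\lambda)$ of $\Ot(k^5)$ vertices in $\Ot(\poly(k)\cdot\tau)$ time. Whenever $u=p_\varphi(v)$, we have
\[
u\in X_\varphi\qquad\text{or}\qquad v\in L_\varphi(u,\varphi(u)).
\]
\end{enumerate}
\end{definition}

Note that structure (B) is too small to store $\varphi$. The next two lemmas are proved in Sections~\ref{s:plane} and~\ref{s:high}. The exponent hidden in $\poly(k)$ is an absolute constant in both.

\begin{lemma}\label{l:plane}
Weighted unit-disk graphs in the plane are $1$-searchable.
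\end{lemma}

\begin{lemma}\label{l:high}
Semialgebraic graphs are $n^{1-\gamma}$-searchable, where $\gamma>0$ depends only on $d$ and on the number and degree of the polynomials.
\end{lemma}

Theorems~\ref{t:plane} and~\ref{t:general} follow from these lemmas and the result below, with $\delta=\gamma/2$ in the second case. The rest of this section is its proof.

\begin{theorem}\label{t:oracle}
For every fixed $\delta\in(0,1)$, every strongly connected $\tau$-searchable graph has an exact distance oracle with $O(n^{2-\eps})$ space and $O(n^\delta\tau)$ query time, where $\eps=\Omega(\delta^2)$.
\end{theorem}

\subsection{Preprocessing}\label{s:prep}

The integers $k\leq K$ are small powers of $n$ that we fix at the end of the section.

To break ties, choose $\eta>0$ so that $n\eta$ is smaller than every positive difference between two numbers of the form $\dist(s,x)+\dist(x,t)$. Put
\[
\via(s,x,t)=\dist(s,x)+\dist(x,t)-\eta x.
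\]
For fixed $s$ and $t$, these $n$ numbers are distinct.

\paragraph{Hubs.}
Let $R_0=V$, and let $R_{i+1}$ be a random subset of $R_i$ of size $\lceil|R_i|/K\rceil$. For $\ell=\lceil\log_Kn\rceil=O(1)$ we have $|R_\ell|=1$. Define
\[
U_i(s,t)=\min_{x\in R_i}\via(s,x,t),\qquad
E_i(s,t)=\{x\in R_i:\via(s,x,t)<U_{i+1}(s,t)\},
\]
and let $\hub_i(s,t)$ be the vertex attaining $U_i(s,t)$. By Fact~\ref{f:sample}(a), we may assume that
\begin{equation}\label{eq:ellipse}
|E_i(s,t)|=\Ot(K)\qquad\text{for all }s,t\text{ and }0\leq i<\ell.
\end{equation}

\begin{observation}\label{o:closed}
Let $x\in E_i(s,t)$. Then $x\in E_i(s,v)$ for every $v$ on a shortest $x\to t$ path, and $x\in E_i(v,t)$ for every $v$ on a shortest $s\to x$ path. Similarly, if $\dist(s,t)<U_1(s,t)$, then $\dist(s,v)<U_1(s,v)$ for every $v$ on a shortest $s\to t$ path.
\end{observation}

\begin{proof}
Use $U_j(s,t)\leq U_j(s,v)+\dist(v,t)$ and $U_j(s,t)\leq\dist(s,v)+U_j(v,t)$.
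\end{proof}

\paragraph{Landmarks.}
For $s,v\in V$, $1\leq i<\ell$ and $x\in R_i$, define
\begin{align*}
D(s,v)&=\{z:\dist(s,v)+\dist(v,z)<U_1(s,z)\},\\
D_i(s,x,v)&=\{z: z\text{ is in the subtree of $v$ in $T_x$, and }x\in E_i(s,z)\}.
\end{align*}
By Observation~\ref{o:closed}, the second set is empty or forms a subtree rooted at $v$. Let $\kappa=\lceil ck\log n\rceil$. By Fact~\ref{f:sample}(a), there is a set $Z$ of $\lceil n/k\rceil$ \emph{landmarks} such that:
\begin{enumerate}[(Z1)]
\item if $|D(s,v)|\geq\kappa$, then $D(s,v)$ contains a landmark;
\item if $|D_i(s,x,v)|\geq\kappa$, then $D_i(s,x,v)$ contains a landmark fewer than $\kappa$ levels below $v$ in $T_x$.
\end{enumerate}
For (Z2), the fact is applied to the first $\kappa$ vertices of the subtree in breadth-first order.

We store the sets $R_i$ and $Z$, all distances to and from $R_1\cup Z$, the trees $T_x$ and $T_x^{\mathrm{rev}}$ for $x\in R_1$, and the values $U_i(s,z)$ for all $s\in V$, $z\in Z$ and $i\geq1$. This takes $O(n^2/k)$ space. The remaining parts of the oracle are described together with the procedures that use them.

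\subsection{Completing a shortest path forest}\label{s:complete}

We now prove a lemma that will be used three times. It says that distances known for some vertices can be extended to all vertices from which a pruned search is short.

Let $Q\subseteq V$ be a nonempty set of sources with real offsets $c_x$, and let
\[
\varphi(v)=\min_{x\in Q}\,\bigl(c_x+\dist(x,v)\bigr).
\]
We assume that this minimum is always attained by a unique source, denoted $\own(v)$.

\begin{observation}\label{o:own}
If $\own(t)=x$, then every vertex $v$ on the $x\to t$ path of $T_x$ has $\own(v)=x$. If moreover $v\neq x$, then $p_\varphi(v)$ is the parent of $v$ in $T_x$.
\end{observation}

\begin{proof}
Let $\own(v)=x$. The minimum of $\varphi(u)+w(u,v)$ over all $u$ is $\varphi(v)$. If $u$ attains it, then $\own(u)$ is an optimal source for $v$. Hence $\own(u)=x$ and $\dist(x,u)+w(u,v)=\dist(x,v)$. Conversely, every $u$ satisfying the last equality attains the minimum. On these vertices $\varphi$ equals $c_x+\dist(x,\cdot)$, so~\eqref{eq:parent} selects the same parent for $\varphi$ and for $\dist(x,\cdot)$. The claim follows by induction from $t$ towards $x$.
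\end{proof}

A \emph{record} is a triple $(v,\lambda,x)$ with $x\in Q$ and $\lambda\geq c_x+\dist(x,v)$. It is \emph{exact} if $\lambda=\varphi(v)$, which forces $x=\own(v)$. The \emph{extension} of a record $(u,\lambda,x)$ to a vertex $v$ is the record $(v,\lambda+w(u,v),x)$.

Suppose that we are given two deterministic procedures. The \emph{seed procedure} takes a vertex $v$ and returns $\bot$ or a record with vertex $v$. If this record is exact, we call $v$ \emph{seeded}. The \emph{test} takes a record and a vertex, and accepts or rejects the corresponding extension. Let $\Reach(v)$ be the set of vertices of all records obtained from the exact record of $v$ by zero or more accepted extensions.

\begin{definition}\label{d:good}
A vertex $t$ with $\own(t)=x$ is \emph{$b$-good} if $x$ is seeded and every unseeded vertex $v$ on the $x\to t$ path of $T_x$ satisfies the following:
\begin{itemize}
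\item the test accepts the extension of the exact record of $p_\varphi(v)$ to $v$;
\item $|\Reach(v)|\leq b$.
\end{itemize}
\end{definition}

\begin{lemma}[Completion]\label{l:complete}
Suppose that both procedures run in time $T$. With $\Ot(n/b)$ additional space one can, given $t$, return $\bot$ or a record with vertex $t$ in $\Ot(\poly(b)(T+\tau))$ time. For every $b$-good vertex $t$, the exact record is returned.
\end{lemma}

\begin{proof}
Build structure (B) for $\varphi$ with parameter $b$. Store the exact records of the vertices of $X_\varphi$, and build structure (A) for $X_\varphi$ with weights $\varphi$. Let $\sigma(v)$ be the better of the seed of $v$ and the extension to $v$ of the exact record of its nearest site. Then $\sigma(v)$ is exact whenever $v$ is seeded or $p_\varphi(v)\in X_\varphi$.

A \emph{search} from a record is Dijkstra's algorithm started with that record alone. When it settles a record $(y,\mu,x)$, it relaxes the accepted extensions to the vertices of $L_\varphi(y,\mu)$. Define a generator on triples $(u,j,j')$, where $u\in V$, $j=\Ot(b^5)$ and $j'\leq b$:
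\begin{enumerate}
\item Compute $\sigma(u)=(u,\lambda,x)$ and extend it to the $j$-th vertex of $L_\varphi(u,\lambda)$.
\item Run a search from the resulting record, and output the $j'$-th settled record.
\end{enumerate}
If any of these objects does not exist, the output is $\bot$. The generator has size $\Ot(nb^6)$ and runs in $\Ot(\poly(b)(T+\tau))$ time. Apply Corollary~\ref{c:gen} with parameter $b$. On query $t$, return the better of $\sigma(t)$ and the best generated record with vertex $t$.

Let $t$ be $b$-good with $\own(t)=x$. Let $u$ be the last vertex on the $x\to t$ path of $T_x$ for which $\sigma(u)$ is exact. It exists because $x$ is seeded. If $u=t$, we are done. Otherwise, let $v$ be the successor of $u$ on the path. Every vertex $y$ after $u$ is unseeded and has $p_\varphi(y)\notin X_\varphi$. By Observation~\ref{o:own}, its predecessor on the path is $y'=p_\varphi(y)$, so $y\in L_\varphi(y',\varphi(y'))$.

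In particular, step 1 produces the exact record of $v$ for some $j$. The search from this record stays inside $\Reach(v)$, so it ends after settling at most $b$ vertices. It settles each $y$ on the path from $v$ to $t$ with value $\varphi(y)$. Indeed, suppose this holds for the predecessor $y'$. Every record of $y$ has value at least $\varphi(y)>\varphi(y')$, so $y$ is not settled before $y'$. When $y'$ is settled, the extension to $y$ is listed, accepted and exact. Thus the exact record of $t$ is generated.
\end{proof}

\subsection{Finding the best hubs}\label{s:hubs}

Storing the sets $E_i(s,z)$ for all $s$ would take about $nK$ words per landmark $z$, which is too much. Our first use of Lemma~\ref{l:complete} compresses them.

\begin{lemma}\label{l:lists}
Let $1\leq i<\ell$ and $z\in Z$. With $\Ot(n)$ additional space one can, given $s$, list $\Ot(K)$ vertices of $R_i$ that include all of $E_i(s,z)$, in $\Ot(\poly(K)\tau)$ time.
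\end{lemma}

\begin{proof}
By Observation~\ref{o:closed}, for each $x\in R_i$ the set $\{v:x\in E_i(v,z)\}$ is empty or forms a subtree of $T_x^{\mathrm{rev}}$ containing the root. Let $F$ be the disjoint union of these subtrees, with nodes written as pairs $(x,v)$. By~\eqref{eq:ellipse}, $F$ has $\Ot(nK)$ nodes.

Repeatedly mark a lowest node whose remaining subtree has more than $K^2$ nodes, and remove that subtree. Mark all the roots as well. This gives $\Ot(n/K)$ marked nodes, which we store. After deleting them from $F$, every component has at most $K^2$ nodes.

By Fact~\ref{f:sample}(b), there are $\Ot(K)$ nonempty sets $Q_j\subseteq R_i$ such that for all $s$ and $x\in E_i(s,z)$, some $j$ has $Q_j\cap E_i(s,z)=\{x\}$. For each $j$, apply Lemma~\ref{l:complete} in the reverse graph with $b=K^2$, sources $Q_j$, and offsets $c_x=\dist(x,z)-\eta x$. Thus $\varphi(v)=\min_{x\in Q_j}\via(v,x,z)$. The seed procedure looks up a table holding the exact record of every vertex $v$ that occurs in a marked pair $(\cdot,v)$. The test accepts an extension from $u$ that yields $(v,\lambda,x)$ if
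\[
u\text{ is the parent of $v$ in }T_x^{\mathrm{rev}},\qquad
\lambda<U_{i+1}(v,z),\qquad\text{and}\qquad (x,v)\text{ is unmarked}.
\]
Both procedures take $\Ot(1)$ time. The space is $\Ot(n/K)$ for each $j$, and $\Ot(n)$ in total. Given $s$, we query all these structures and list the sources of the returned records.

Let $Q_j\cap E_i(s,z)=\{x\}$. Then $x=\own(s)$ in the $j$-th structure, and the path from $x$ to $s$ in $T_x^{\mathrm{rev}}$ lies in $F$. Its first vertex is seeded. If a vertex $v$ on it is unseeded, then $(x,v)$ is unmarked and the extension to $v$ is accepted. All further accepted extensions stay in the component of $(x,v)$, so $|\Reach(v)|\leq K^2$. Hence $s$ is $K^2$-good and $x$ is listed.
\end{proof}

The next lemma passes from one level of hubs to the next. Its point is that the cost $t_{i+1}$ of the sparser level is multiplied only by a power of $k$, and not by a power of $K$.

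\begin{lemma}\label{l:level}
Let $1\leq i<\ell$, and suppose that $\hub_{i+1}(s,t)$ can be found in time $t_{i+1}$ for all $s,t$. With $\Ot(n^2/k)$ additional space, $\hub_i(s,t)$ can be found in time
\begin{equation}\label{eq:rec}
t_i=\Ot\bigl(\poly(k)\cdot(\poly(K)\,\tau+t_{i+1})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We build a structure of size $\Ot(n/k)$ for each $s$. Take $Q=R_i$ and $c_x=\dist(s,x)-\eta x$. Then $\varphi=U_i(s,\cdot)$ and $\own=\hub_i(s,\cdot)$.

Consider the following generator on triples $(z,j,j')$, where $z\in Z$, $j=\Ot(K)$ and $0\leq j'<\kappa$. Let $x$ be the $j$-th vertex that Lemma~\ref{l:lists} lists for $s$ and $z$. Let $v$ be the ancestor of $z$ that lies $j'$ levels above it in $T_x$. Output the record $(v,\via(s,x,v),x)$. This generator has size $\Ot(nK)$. By Corollary~\ref{c:gen}, $\Ot(n/k)$ space suffices to find the best generated record for a given vertex $v$ in $\Ot(\poly(K)\tau)$ time. The seed procedure returns this record, or $(v,c_v,v)$ if $v\in R_i$ and that is better.

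The test accepts an extension from $u$ that yields $(v,\lambda,x)$ if $u$ is the parent of $v$ in $T_x$ and $\lambda<U_{i+1}(s,v)$. It takes $\Ot(t_{i+1})$ time. Apply Lemma~\ref{l:complete} with $b=\kappa$. On query $t$, return whichever of $\hub_{i+1}(s,t)$ and the source of the returned record has the smaller value of $\via(s,\cdot,t)$.

Let $x=\hub_i(s,t)$. If $x=\hub_{i+1}(s,t)$, the answer is correct. Otherwise $x\in E_i(s,t)$, and we show that $t$ is $\kappa$-good. The vertex $x$ is seeded by $(x,c_x,x)$. Let $v$ be an unseeded vertex on the $x\to t$ path of $T_x$. The extension to $v$ is accepted by Observation~\ref{o:closed}, and $\Reach(v)\subseteq D_i(s,x,v)$. If the latter set had at least $\kappa$ elements, then by (Z2) the generator would output the exact record $(v,\via(s,x,v),x)$, and $v$ would be seeded. So $|\Reach(v)|<\kappa$.
\end{proof}

\subsection{Query algorithm}\label{s:query}

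On the last level the trees $T_x$ are no longer stored. The seeds come from $A^*$ searches instead.

\begin{lemma}\label{l:astar}
Let $z\in Z$. With $\Ot(n)$ additional space one can, given $s$, list $\Ot(K)$ pairs $(v,\lambda)$ with $\lambda\geq\dist(s,v)$ in $\Ot(K^2\tau)$ time. The list contains $(v,\dist(s,v))$ for every $v$ such that $z\in D(s,v)$.
\end{lemma}

\begin{proof}
Take a balanced binary tree with leaf set $V$. At each node, build structure (A) of the reverse graph for the vertices below it, with weights $\dist(\cdot,z)$. Given $y$ and a threshold, we can then list all $y'$ for which $w(y,y')+\dist(y',z)$ is below the threshold. To do so we descend into exactly those nodes whose minimum is below it. This costs $\Ot(\tau)$ time, plus $\Ot(\tau)$ per listed vertex.

Run Dijkstra's algorithm from $s$. When $y$ is settled with value $\mu$, relax only the edges $yy'$ with
\[
\mu+w(y,y')+\dist(y',z)<U_1(s,z).
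\]
Every such $y'$ belongs to $E_0(s,z)$. By~\eqref{eq:ellipse}, we settle $\Ot(K)$ vertices and relax $\Ot(K)$ edges from each. Output the settled vertices with their values.

If $z\in D(s,v)$, then every $y$ on a shortest $s\to v$ path satisfies
\[
\dist(s,y)+\dist(y,z)\leq\dist(s,v)+\dist(v,z)<U_1(s,z).
\]
By induction along the path, all of its edges are relaxed and $v$ is settled with value $\dist(s,v)$.
\end{proof}

\begin{lemma}\label{l:last}
Suppose that $\hub_1(s,t)$ can be found in time $t_1$ for all $s,t$. With $\Ot(n^2/k)$ additional space, $\dist(s,t)$ can be found in time $t_0$ given by~\eqref{eq:rec} with $i=0$.
\end{lemma}

\begin{proof}
Fix $s$ and take $Q=\{s\}$ and $c_s=0$, so that $\varphi=\dist(s,\cdot)$. Consider the generator that maps $(z,j)$ to $(v,\lambda,s)$, where $(v,\lambda)$ is the $j$-th pair that Lemma~\ref{l:astar} lists for $s$ and $z\in Z$. Corollary~\ref{c:gen} turns it into a seed procedure with $\Ot(n/k)$ space and $\Ot(\poly(K)\tau)$ time. We also seed $s$ by $(s,0,s)$. The test accepts an extension that yields $(v,\lambda,s)$ if $\lambda<U_1(s,v)$. Apply Lemma~\ref{l:complete} with $b=\kappa$.

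To answer a query $(s,t)$, we compute $x=\hub_1(s,t)$ and the value $\lambda$ of the record returned for $t$, with $\lambda=\infty$ if there is none. We output
\[
\min\{\lambda,\ \dist(s,x)+\dist(x,t)\}.
\]
Both terms are at least $\dist(s,t)$. If $\dist(s,t)\geq U_1(s,t)$, then the second term exceeds $\dist(s,t)$ by at most $n\eta$. By the choice of $\eta$, it equals $\dist(s,t)$.

Suppose now that $\dist(s,t)<U_1(s,t)$, and let $v$ be an unseeded vertex on the $s\to t$ path of $T_s$. By Observation~\ref{o:closed}, the extension to $v$ is accepted and $v\in D(s,v)$. Any record with vertex $z$ obtained by extensions from the exact record of $v$ has value at least $\dist(s,v)+\dist(v,z)$. Hence $\Reach(v)\subseteq D(s,v)$. Since $v$ is unseeded, Lemma~\ref{l:astar} shows that $D(s,v)$ contains no landmark. By (Z1), $|\Reach(v)|<\kappa$. Thus $t$ is $\kappa$-good and $\lambda=\dist(s,t)$.
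\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:oracle}]
Build the structures of Lemmas~\ref{l:lists} and~\ref{l:astar} for all landmarks. We have $t_\ell=O(1)$ because $|R_\ell|=1$. Apply Lemma~\ref{l:level} for $i=\ell-1,\ldots,1$, and then Lemma~\ref{l:last}. The total space is $\Ot(n^2/k)$. By~\eqref{eq:rec}, for a sufficiently large absolute constant $C$,
\[
t_0=\Ot\bigl(k^{C\ell}K^C\tau\bigr).
\]
Set $K=\lceil n^{\delta/(3C)}\rceil$, which gives $\ell\leq\lceil3C/\delta\rceil$, and set $k=\lceil n^{\delta/(3C\ell)}\rceil$. As $C$ is large, all parameters passed to Lemma~\ref{l:invert} and to structure (B) are admissible. We get $t_0=\Ot(n^{2\delta/3}\tau)=O(n^\delta\tau)$ and $k=n^{\Omega(\delta^2)}$.
\end{proof}

\section{Searching in the plane}\label{s:plane}

In this section we prove Lemma~\ref{l:plane}. Scale the input so that $r=1$. We call $u$ a \emph{neighbor} of $v$ if $\|u-v\|\leq1$, so every vertex is its own neighbor. The graph equals its reverse.

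We use two classical results. First, point location in a plane straight-line graph of size $m$, and nearest neighbor search among $m$ additively weighted sites, take $O(m)$ space and $O(\log m)$ time~\cite{EGS86,For87}. Second, for $1\leq\rho\leq m$, every $m$-vertex planar graph has a set of $O(m/\sqrt\rho)$ vertices whose removal leaves components of at most $\rho$ vertices~\cite{Fre87}.

\subsection{Nearest sites}

Structure (A) rests on an observation of Wang and Xue~\cite{WX20}.

\begin{observation}\label{o:wx}
Let $u_0$ be a neighbor of $v$. If $a(u)\geq a(u_0)$ and $a(u)+\|u-v\|\leq a(u_0)+\|u_0-v\|$, then $u$ is a neighbor of $v$.
\end{observation}

Sort $X$ by weight and build a balanced binary tree on the sorted list. At each node, store an unweighted and a weighted nearest neighbor structure for the sites below it. Given $v$, the unweighted structures let us descend to the first neighbor $u_0$ of $v$ in the list. If there is none, any answer is correct. Otherwise, the suffix starting at $u_0$ contains all neighbors of $v$ in $X$ and splits into $O(\log n)$ subtrees. We find the site of this suffix that minimizes $a(u)+\|u-v\|$. By Observation~\ref{o:wx}, it is a neighbor of $v$, so it is the answer. The space is $\Ot(|X|)$ and the time is $O(\log^2n)$.

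\subsection{Splitting the parent edges into non-crossing families}

We turn to structure (B). Fix $\varphi$ and $k$, and write $u\prec u'$ if $(\varphi(u),u)$ is lexicographically smaller than $(\varphi(u'),u')$.

Let $Y$ be a random set of $\lceil n/k\rceil$ vertices, and let $y(v)$ be the $\prec$-first neighbor of $v$ in $Y$. If there is none, we regard $y(v)$ as coming after all vertices. A neighbor $u$ of $v$ is \emph{early} if $u\prec y(v)$. By Fact~\ref{f:sample}(a), every vertex has $\Ot(k)$ early neighbors. By Fact~\ref{f:sample}(b), there are sets $Q_1,\ldots,Q_J\subseteq V$, with $J=\Ot(k)$, such that each early neighbor of each $v$ is the only early neighbor of $v$ in some $Q_j$.

Cut the $\prec$-sorted list of $V$ just before each element of $Y$, and build a balanced binary tree on the resulting $O(n/k)$ blocks. The union of the blocks below a node is a \emph{canonical set}. For each $v$, split the prefix $\{u:u\prec y(v)\}$ and the complementary suffix into $O(\log n)$ canonical sets. We call them the \emph{sets of $v$}. For a canonical set $C$, let $V_C$ consist of the vertices that have $C$ among their sets, and let $P_C=C\cup V_C$. Then
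\begin{equation}\label{eq:total}
\sum_C|P_C|=O(n\log n).
\end{equation}

An \emph{instance} is a pair $(C,j)$, where $C$ is a canonical set and $0\leq j\leq J$. For $j=0$ its \emph{sites} are the points of $C$, with weights $\varphi$. For $j\geq1$ they are the points of $C\cap Q_j$, with weights $0$. We discard instances without sites. A site \emph{controls} a point $q\in\R^2$ if it minimizes the sum of its weight and its Euclidean distance to $q$, with ties broken by $\prec$. The connectivity radius plays no role in this definition.

\begin{lemma}\label{l:cover}
If $u=p_\varphi(v)$, then $u$ controls $v$ in some instance $(C,j)$ with $u\in C$ and $v\in V_C$.
\end{lemma}

\begin{proof}
Let $C$ be the set of $v$ that contains $u$. Suppose first that $u$ is an early neighbor. Choose $j$ so that $u$ is the only early neighbor of $v$ in $Q_j$. All of $C$ precedes $y(v)$, so every other site of $(C,j)$ is at distance more than $1$ from $v$. Hence $u$ controls $v$.

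Otherwise $u$ lies in the suffix starting at $y(v)$. Let $u^*$ minimize $\varphi(u^*)+\|u^*-v\|$ over this suffix, with ties broken by $\prec$. By Observation~\ref{o:wx} with $u_0=y(v)$, the vertex $u^*$ is a neighbor of $v$. Since $u$ is the best neighbor under the same rule, $u=u^*$. In particular, $u$ controls $v$ in $(C,0)$.
\end{proof}

\begin{lemma}\label{l:star}
If a site $u$ controls $q$, then it controls every point of the segment $uq$.
\end{lemma}

\begin{proof}
Let $q'$ lie on the segment. When we move from $q'$ to $q$, the distance to $u$ grows by exactly $\|q-q'\|$, and the distance to any other site grows by at most that much. So a site that beats $u$ at $q'$ also beats it at $q$.
\end{proof}

\subsection{Candidate children}

We now compress each instance with a separator, in the spirit of succinct point location~\cite{BCHMM08}. Call $C$ \emph{small} if $|P_C|\leq k^4$, and \emph{large} otherwise.

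Consider an instance $(C,j)$ with $C$ large. Join each $v\in V_C$ by a segment to the site that controls it. By Lemma~\ref{l:star}, segments of different sites are disjoint. Segments of the same site lie on rays from that site. After subdividing all segments at the points of $P_C$ and merging duplicates, we therefore get a plane straight-line graph on $P_C$. Add the corners of a large enclosing triangle and complete this graph to a triangulation $H$.

Choose a set $S$ of $O(|P_C|/k^2)$ vertices of $H$, including the three corners, such that every component of $H-S$ has at most $k^4$ vertices. We store a point location structure for the induced plane graph $H[S]$. For each point of $S$, we add the site that controls it to $X_\varphi$.

\begin{lemma}\label{l:face}
Every face of $H[S]$ contains at most $k^4$ points of $P_C$. If a site $u\notin X_\varphi$ controls $v\in V_C$, then $u$ and $v$ lie in the same open face of $H[S]$.
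\end{lemma}

\begin{proof}
Two vertices of $H$ in the same face of $H[S]$ are joined by a polygonal curve that avoids $H[S]$ and all other vertices, and crosses edges transversally. Every edge that it crosses has an endpoint outside $S$. Within one triangle of $H$, the vertices outside $S$ are pairwise adjacent. Following the curve, we see that the two vertices belong to the same component of $H-S$. This proves the first claim.

For the second claim, $u$ controls the whole segment $uv$. As $u\notin X_\varphi$, this segment contains no point of $S$. It is thus a path of $H-S$ and does not meet $H[S]$.
\end{proof}

The \emph{address} of a point in the instance $(C,j)$ is the triple consisting of $C$, $j$ and the open face of $H[S]$ that contains the point. It is $\bot$ if the point lies on $H[S]$. If $C$ is small, we store only this fact, and we define the address of every point to be $C$ for $j=0$ and $\bot$ for $j\geq1$.

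By~\eqref{eq:total}, the point location structures have total size $\Ot(Jn/k^2)=\Ot(n/k)$. The same bound holds for $|X_\varphi|$ and for the number of addresses, which we number consecutively. We also store the shape of the binary tree, the values of $\varphi$ on $Y$, and the tree of unweighted nearest neighbor structures for $Y$ sorted by $\prec$. With these we can compute $y(v)$, and hence the sets of $v$, in $\Ot(1)$ time. The contents of the sets $C$, $V_C$ and $Q_j$ are not stored.

Let $f(v,i,j)$ be the address of $v$ in $(C,j)$, where $C$ is the $i$-th set of $v$. The function $f$ has a domain of size $\Ot(nk)$ and is computable in $\Ot(1)$ time. By Lemma~\ref{l:face} and the definition of a small set, each address has at most $k^4$ preimages. Lemma~\ref{l:invert} with $\Delta=k^4$ lists them in $\Ot(\poly(k))$ time using $\Ot(n/k)$ space.

To compute $L_\varphi(u,\lambda)$, we locate the pair $(\lambda,u)$ among the blocks by binary search in $Y$. For each of the $O(\log n)$ canonical sets $C$ containing that block, and for each $j$, we find the address of $u$ in $(C,j)$. We list all vertices $v$ that occur in a preimage of one of these addresses. The list has $\Ot(k^5)$ elements.

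Suppose that $u=p_\varphi(v)\notin X_\varphi$ and $\lambda=\varphi(u)$. Then we try the set $C$ given by Lemma~\ref{l:cover}. If $C$ is small, all of $V_C$ is listed. If $C$ is large, then $u$ and $v$ share an address by Lemma~\ref{l:face}. In both cases $v$ is listed. This completes the proof of Lemma~\ref{l:plane}.

\section{Searching in higher dimensions}\label{s:high}

In this section we prove Lemma~\ref{l:high}. The reverse of a semialgebraic graph is semialgebraic, so it suffices to treat $G$ itself. We need the following form of range searching.

\begin{fact}\label{f:range}
For any fixed dimension and degree there is $\alpha\in(0,1/2]$ with the following property. Any $m$ points can be stored in $O(m)$ space so that the points satisfying a given Boolean formula of size $q$ in polynomial inequalities can be listed in $O(q^2m^{1-\alpha})$ time, plus $O(1)$ time per listed point.
\end{fact}

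\begin{proof}
Map each point to the vector of its monomials, so that polynomials become affine functions on $\R^D$ for a constant $D$. By Matou\v{s}ek's partition theorem~\cite{Mat92}, the points can be split into $O(\sqrt m)$ groups of size $O(\sqrt m)$, each enclosed in a relatively open simplex, such that every hyperplane crosses $O(m^{(1-1/D)/2})$ of the simplices. Here ``crosses'' means ``meets but does not contain''. The formula is constant on every simplex that none of its hyperplanes crosses. The points in the remaining groups are tested one by one. This gives $\alpha=1/(2D)$.
\end{proof}

For a function $\varphi$, say that $u$ \emph{beats} $u'$ at $v$ if the triple~\eqref{eq:parent} is smaller for $u$ than for $u'$. By the Tarski--Seidenberg theorem, this relation is described by a formula of constant complexity. Its variables are the coordinates of $u,u',v$, the values $\varphi(u),\varphi(u')$, and the numbers of $u$ and $u'$. We fix an $\alpha$ that is valid for all uses of Fact~\ref{f:range} below.

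\paragraph{Nearest sites.}
Here $\varphi=a$ is defined on $X$. Take random sets $X=X_0\supseteq X_1\supseteq\cdots$, halving the size each time until one site is left. Store each $X_j$ in the structure of Fact~\ref{f:range}, representing a site by its coordinates, its weight and its number. By Fact~\ref{f:sample}(a), for every $v\in V$ only $O(\log n)$ sites of $X_j$ beat the best site of $X_{j+1}$ at $v$. One range query lists them. Going from the last set to the first, we find the site that beats all others at $v$ in $\Ot(|X|^{1-\alpha})$ time. This gives structure (A).

\paragraph{Candidate children.}
We use conflict lists in the style of Clarkson and Shor~\cite{CS89}, and compute them on demand. Take random sets $Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_h$ of vertices, halving the size each time, with $|Y_0|=\lceil n/k\rceil$ and $|Y_h|=\Theta(n^{\alpha/3})$. Store the nearest site structure of each $Y_j$ with weights $\varphi$. This takes $\Ot(n/k)$ space. Define
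\[
C_j(u)=\{v\in V: u\text{ beats every vertex of $Y_j$ at }v\}.
\]
Then $C_0(u)\subseteq C_1(u)\subseteq\cdots\subseteq C_h(u)$.

Each $Y_j$ is a uniformly random subset of $V$. By Fact~\ref{f:sample}(a), every $v$ belongs to $C_j(u)$ for at most $m_j$ vertices $u$, where $m_j=O(n\log n/|Y_j|)$. So at most $n/k$ vertices $u$ have $|C_j(u)|>km_j$. Let $X_\varphi$ consist of these vertices, for all $j$, together with $Y_0$. Then $|X_\varphi|=\Ot(n/k)$.

The shared structure of Definition~\ref{d:search} is that of Fact~\ref{f:range} for the point set $V$. Given $(u,\lambda)$, we proceed as if $\varphi(u)=\lambda$. We first list $C_h(u)$ by one range query with a formula of size $O(|Y_h|)$. Then, for $j=h-1,\ldots,0$, we extract $C_j(u)$ from $C_{j+1}(u)$ by finding the best site of $Y_j$ for each $v\in C_{j+1}(u)$. We return $C_0(u)$. If at any moment a list $C_j(u)$ grows beyond $km_j$, we stop and return the empty list.

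The output has at most $km_0=\Ot(k^2)$ vertices. The running time is
\[
\Ot\Bigl(|Y_h|^2n^{1-\alpha}+\sum_{j=0}^h\frac{kn}{|Y_j|}\cdot|Y_j|^{1-\alpha}\Bigr)=\Ot\bigl(k\,n^{1-\alpha^2/3}\bigr).
\]
Suppose that $u=p_\varphi(v)\notin X_\varphi$ and $\lambda=\varphi(u)$. Then the procedure does not stop early. Since $u\notin Y_0$ and $u$ beats every other vertex at $v$, we have $v\in C_0(u)$. This gives structure (B) and proves Lemma~\ref{l:high} with $\gamma=\alpha^2/3$.

\section{Simulating layered graphs in the plane}\label{s:embed}

In this section we prove Theorem~\ref{t:embed} and Corollary~\ref{c:hard}. The notation is independent of the previous sections. The points will form tiny clusters placed at unit intervals along a line. We first describe an idealized model of such a graph.

\paragraph{Strip formulation.}
A \emph{strip} is a sequence of \emph{columns}. Each column is a set of \emph{nodes} $(x,y)\in\mathbb Z^2$. There is an arc from a node $(x,y)$ to a node $(x',y')$ of the next column if and only if
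\begin{equation}\label{eq:arc}
(y'-y)^2\leq x-x'.
\end{equation}
The \emph{cost} of this arc is $(y'-y)^2$. A column is \emph{flat} if all its nodes have the same $x$-coordinate. The following gadget slides two arbitrary sets of nodes past each other.

\begin{lemma}\label{l:shift}
Let $A,B\subseteq Y\subseteq\mathbb Z$ and $D\in\mathbb Z$. Let $P\geq1$ be an integer with $|D|\leq P$ and $Y\subseteq[-P,P]$. There is a strip with five columns and with coordinates of magnitude $O(P^2)$ such that:
\begin{enumerate}[(a)]
\item the first and last columns are flat, with $y$-coordinates $Y$ and $(A+D)\cup(B-D)$ respectively, and every other column has $|A|+|B|$ nodes;
\item every path from the first column to the last costs at least $D^2$;
\item a path of cost $D^2$ from $y$ to $y'$ exists if and only if $y\in A$ and $y'=y+D$, or $y\in B$ and $y'=y-D$.
\end{enumerate}
\end{lemma}

\begin{proof}
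Let $M=7P^2$. Column $0$ has $x=0$ and column $4$ has $x=-3M$. Each $y\in A$ contributes an \emph{$A$-node}, and each $y\in B$ a \emph{$B$-node}, to each of the other columns:
\[
\begin{array}{c|c|c}
\text{column}&y\in A&y\in B\\\hline
1&(-M-2Dy,\ y)&(-2M+2Dy,\ y)\\
2&(-M-2Dy-D^2,\ y+D)&(-2M+2Dy,\ y)\\
3&(-M-2Dy-D^2,\ y+D)&(-2M+2Dy-D^2,\ y-D)
\end{array}
\]
Since $M>6P^2$, every $B$-node has a smaller $x$-coordinate than every $A$-node. So no arc leads from a $B$-node to an $A$-node.

For the $A$-node of $y_1$ in column $1$ and the $A$-node of $y_2$ in column $2$, condition~\eqref{eq:arc} reads
\[
(y_2-y_1+D)^2\leq2D(y_2-y_1)+D^2.
\]
This holds exactly when $y_1=y_2$, and then the arc costs $D^2$. The same computation with $-D$ applies to $B$-nodes in columns $2$ and $3$.

Consider a path through the strip. If it uses an $A$-node in column $2$, it also uses one in column $1$. If it uses a $B$-node in column $2$, it also uses one in column $3$. Either way it contains one of the above arcs of cost $D^2$, which proves (b). If its total cost is $D^2$, then all its other arcs preserve the $y$-coordinate, so its ends are as in (c). Conversely, the three nodes contributed by one element of $A$ or $B$ extend to a path of cost $D^2$, because $x$ never increases along it.
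\end{proof}

\paragraph{Encoding the arcs.}
We concatenate gadgets by translating them in the $x$-direction and identifying the last column of each with the first column of the next. A node $(x,y)$ of one of these flat columns has \emph{label} $(y+\sigma)/2$, where $\sigma$ is the sum of the parameters $D$ of all preceding gadgets. In terms of labels, a path of cost $D^2$ through a gadget either adds $D$ to a label from $A$ or preserves a label from $B$.

Let $N$ be the power of two with $m\leq N<2m$, and number the vertices of each layer by distinct integers from $\{0,\ldots,N-1\}$. Vertex number $u$ of $V_i$ gets the label $u$ if $i$ is even, and $Nu$ if $i$ is odd. Labels of consecutive layers thus occupy disjoint sets of $\log_2N$ bit positions.

Consider the arcs from $V_i$ to $V_{i+1}$. An arc whose ends have labels $a$ and $a'$ is given a \emph{trajectory} of $2\log_2N$ steps that starts at $a$. The first half goes through the bit positions of $V_{i+1}$ and switches on the bits of $a'$, reaching $a+a'$. The second half goes through the bit positions of $V_i$ and switches off the bits of $a$, reaching $a'$. In any one step, all trajectories that change do so by the same amount $D=\pm2^\beta$. We implement this step by one gadget. The set $A$ holds the current labels of the trajectories that change, and $B$ holds those of the trajectories that do not.

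Doing this for all layers gives a strip with $n=O(m\log m)$ nodes and coordinates of magnitude $\poly(m)$. Its first column represents $V_0$ and its last column represents $V_h$. Let $c_0$ be the sum of $D^2$ over all gadgets.

\begin{lemma}\label{l:strip}
Every path from the first column to the last costs at least $c_0$. A path of cost $c_0$ joins the nodes of $s\in V_0$ and $t\in V_h$ if and only if $s$ reaches $t$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{l:shift}(b). A path of the layered graph gives a path of cost $c_0$ by following the trajectories of its arcs.

Conversely, a path of cost $c_0$ obeys Lemma~\ref{l:shift}(c) in every gadget. Suppose it enters the gadgets of one layer with label $a$ and leaves them with label $a'$. The first half of these gadgets does not alter the bit positions of $V_i$, and the second half does not alter those of $V_{i+1}$. So its label in the middle is $a+a'$. This label is present there only if the corresponding arc exists.
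\end{proof}

\paragraph{Correspondence to unit-disk graphs.}
It remains to realize the strip by points.

\begin{proof}[Proof of Theorem~\ref{t:embed}]
Let the columns be $0,\ldots,L$, with $x=0$ in the first and $x=x_L$ in the last. Number the nodes $1,\ldots,n$. Let $W=\poly(m)$ be an integer that exceeds $n$, the magnitudes of all coordinates, and a sufficiently large constant. Put $\zeta=W^{-4}$ and $\theta=W^{-10}$. We place node number $\nu$, with coordinates $(x,y)$ in column $j$, at the point
\[
\Bigl(j+\tfrac{\theta^2}{4}(2x-j),\ \ \theta(y+\zeta\nu)\Bigr),
\]
and take $r=1$. Each column has Euclidean diameter $O(\theta W)$, so it is a clique. Any two points are at distance at least $\theta\zeta$. No edge joins columns whose indices differ by more than one.

For $(x,y)$ in one column and $(x',y')$ in the next, expanding the square root shows that the two points are at distance
\begin{equation}\label{eq:len}
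1+\frac{\theta^2}{2}\Bigl((y'-y)^2-(x-x')-\frac12+O(W^{-2})\Bigr).
\end{equation}
As the coordinates of the nodes are integers, the two points are adjacent exactly when~\eqref{eq:arc} holds. Set
\[
\Lambda=L+\frac{\theta^2}{2}\Bigl(c_0+\frac12+x_L-\frac L2\Bigr).
\]
Since $c_0$ is the cost of some path, $c_0=O(W^3)$, and so $\Lambda=L+O(\theta^2W^3)$.

Consider a path of $G$ from column $0$ to column $L$. If it has exactly $L$ edges, it is a path of the strip, say of cost $c$. Summing~\eqref{eq:len}, its length is
\[
\Lambda+\frac{\theta^2}{2}\Bigl(c-c_0-\frac12+O(1/W)\Bigr).
\]
This is at most $\Lambda$ if and only if $c\leq c_0$.

If the path has more than $L$ edges, then $L$ of them join consecutive columns and have length at least $1-O(\theta^2W)$ each. Its length is therefore at least $L-O(\theta^2W^2)+\theta\zeta$. This exceeds $\Lambda$, because $\theta\zeta=W^{-14}$ while $\theta^2W^3=W^{-17}$. Together with Lemma~\ref{l:strip}, this proves (a).

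Any two consecutive columns are joined by an edge. So vertices in columns $j\leq j'$ are at distance at most $j'-j+O(\theta W^2)$ in $G$. This is less than $\Lambda$ unless $j=0$ and $j'=L$, and (b) follows from (a). Finally, scaling by $4W^{20}$ turns all coordinates, the radius and $\Lambda$ into integers with $O(\log m)$ bits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hard}]
In each case we first delete, in linear time, the vertices that lie on no path from the first layer to the last. Pairs involving a deleted vertex are unreachable.

For (a), let $V_0$ and $V_2$ be copies of the family and let $V_1$ be the union of its sets, with arcs given by membership. Two sets intersect if and only if the first reaches the second. Apply Theorem~\ref{t:embed}(a).

For (c), use the same graph with $V_0$ and $V_2$ being the supports of the two lists of vectors. An orthogonal pair is an unreachable pair. Apply Theorem~\ref{t:embed}(b).

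For (b), we use color coding~\cite{AYZ95}. Color the vertices randomly with $0,\ldots,k-1$, and keep only the arcs from color $i$ to color $i+1\bmod k$. Split each vertex of color $0$ into a source in $V_0$ and a sink in $V_k$. A path between the two copies of a vertex is a $k$-cycle, and a fixed $k$-cycle yields such a path with probability at least $k^{-k}$. Build the oracle for the graph of Theorem~\ref{t:embed} and ask at most $m$ queries, one for each remaining vertex of color $0$. Repeating $O(k^k)$ times gives the claim.
\end{proof}

\end{document}
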